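# Sharp Lieb–Thirring inequalities for higher order operators, and an improvement of Lieb's bound on the number of bound states

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine sharp Lieb–Thirring constants for $(-\Delta)^l-V$ with $l\ne1$. In dimension one the constant is the semiclassical one for every integer $l$ and all $\gamma\ge 3/2$. This settles a problem left open by Förster and Östensson. In every dimension and for every real $l>0$ the same holds for $\gamma\ge3$, and in this generality the exponent 3 is optimal. We also prove a sharp semiclassical trace inequality for the Birman–Schwinger operator of an arbitrary kinetic energy. It improves the Cwikel–Lieb–Rozenblum constant in every dimension $d\ge3$. In dimension three it lowers Lieb's 1976 constant from $0.1156$ to $0.1075$.

## 1. Introduction

Let $l>0$, $d\ge1$ and $\kappa=d/(2l)$. Let $L_{l,\gamma,d}$ be the best constant in

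$$
\operatorname{Tr}\big((-\Delta)^l-V\big)_-^\gamma\le L_{l,\gamma,d}\int_{\mathbb R^d}V^{\gamma+\kappa}\,dx,\qquad 0\le V\in L^{\gamma+\kappa}(\mathbb R^d).\tag{1}
$$

For $\gamma=0$ the left side is the number $N((-\Delta)^l-V)$ of negative eigenvalues. Weyl asymptotics give

$$
L_{l,\gamma,d}\ge L^{\rm cl}_{l,\gamma,d}:=\int_{\mathbb R^d}(1-|\xi|^{2l})_+^\gamma\frac{d\xi}{(2\pi)^d}
=\frac{|B_d|}{(2\pi)^d}\,\frac{\Gamma(\gamma+1)\Gamma(\kappa+1)}{\Gamma(\gamma+\kappa+1)},
$$

where $B_d$ is the unit ball. Aizenman and Lieb [AL] observed that $L_{l,\gamma,d}/L^{\rm cl}_{l,\gamma,d}$ is nonincreasing in $\gamma$, because

$$
t_+^{\gamma'}=C_{\gamma,\gamma'}\int_0^\infty(t-\tau)_+^\gamma\,\tau^{\gamma'-\gamma-1}\,d\tau\qquad(\gamma'>\gamma).\tag{2}
$$

### 1.1 Previous results

**Sharp constants.** For $l=1$ one has $L=L^{\rm cl}$ when $\gamma\ge3/2$. This is due to Lieb–Thirring [LT] and Aizenman–Lieb [AL] for $d=1$, and to Laptev–Weidl [LW] for all $d$. For $l=d=1$, the case $\gamma=1/2$ was solved by Hundertmark–Lieb–Thomas [HLT] and the case $\gamma=1$ by Read–Schulz [RS]. The remaining one-dimensional cases were resolved very recently; see the account in [FHN, §1].

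Förster and Östensson [FÖ] pointed out that for $l>1$ no sharp constant was known, even in dimension one. They singled out the question whether $L_{2,\gamma,1}=L^{\rm cl}_{2,\gamma,1}$ for $\gamma\ge7/4$, and they proved $L_{2,\gamma,1}\le2.15\,L^{\rm cl}_{2,\gamma,1}$ for $\gamma\ge3/4$. Better non-sharp bounds for $\gamma\ge1$ were obtained in [FHJN, CR]. To my knowledge, no constant $L_{l,\gamma,d}$ with $l\neq1$ has been determined.

**The number of bound states.** For $\gamma=0$ and $\kappa>1$, (1) is the Cwikel–Lieb–Rozenblum (CLR) inequality. For $l=1$ and $d=3,4$, the best known constants are still those of Lieb [Li], in particular $L_{1,0,3}\le0.1156$. For $d\ge5$ they come from the method of Hundertmark, Kunstmann, Ried and Vugalter [HKRV], whose variational problem was solved by Carvalho Corso and Ried [CR].

### 1.2 New results

**Theorem 1.** *For every integer $l\ge2$ and every $\gamma\ge3/2$,*
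$$L_{l,\gamma,1}=L^{\rm cl}_{l,\gamma,1}.$$

In particular $\operatorname{Tr}(\partial^4-V)_-^{7/4}\le\frac{21\sqrt2}{128}\int V^2$, which answers the question in [FÖ].

The next results hold for any kinetic energy $T=T(-\mathrm i\nabla)$. Let $T,V:\mathbb R^d\to[0,\infty)$ be measurable. In this generality, eigenvalues are understood as the max–min values (8) below. Define

$$
F(t)=t-\frac1t-2\log t\quad(t\ge1),\qquad F(t)=0\quad(0\le t\le1).
$$

**Theorem 2.** *If $T>0$ almost everywhere, then*

$$
\operatorname{Tr}F\big(V^{1/2}\,T(-\mathrm i\nabla)^{-1}\,V^{1/2}\big)\le\iint F\Big(\frac{V(x)}{T(\xi)}\Big)\frac{dx\,d\xi}{(2\pi)^d}.\tag{3}
$$

*For $T=|\xi|^{2l}$ with $\kappa>1$, the constant $1$ in front of the integral is sharp.*

**Corollary 3.** *If $\kappa=d/(2l)>1$, then*

$$
L_{l,0,d}\le R(\kappa)\,L^{\rm cl}_{l,0,d},\qquad R(\kappa)=\frac{2}{\kappa(\kappa^2-1)}\,\inf_{\theta>1}\frac{\theta^\kappa}{F(\theta)}.\tag{4}
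$$

*In particular, $N(-\Delta-V)\le0.1075\int_{\mathbb R^3}V^{3/2}\,dx$.*

For the Laplacian, the upper bounds on $L_{1,0,d}/L^{\rm cl}_{1,0,d}$ compare as follows.

| $d$ | 3 | 4 | 5 | $\ge6$ | $\to\infty$ |
|---|---|---|---|---|---|
| best of [Li], [HKRV] | 6.85 | 6.03 | 5.95 | 5.62–5.77 | 5.62 |
| Corollary 3 | 6.365 | 5.271 | 4.928 | 4.777 | 4.464 |

The refinement [CR] lowers the values of [HKRV] by a few per cent; they stay above $5.3$. For $d=3$ the Sobolev inequality gives the lower bound $8/\sqrt3\approx4.62$.

**Theorem 4.** (a) *For all $T,V$ as above and all $\gamma\ge3$,*

$$
\operatorname{Tr}\big(T(-\mathrm i\nabla)-V\big)_-^\gamma\le\iint\big(T(\xi)-V(x)\big)_-^\gamma\,\frac{dx\,d\xi}{(2\pi)^d}.\tag{5}
$$

*Hence $L_{l,\gamma,d}=L^{\rm cl}_{l,\gamma,d}$ for all $l>0$, $d\ge1$ and $\gamma\ge3$.*

(b) *If $0<l<1/4$, then $L_{l,\gamma,1}>L^{\rm cl}_{l,\gamma,1}$ for every $0\le\gamma<3$.*

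Theorem 2 rests on the matrix inequality (6), which appears to be new. Theorem 4(a) needs only its limiting case (7). That case is known: it is contained in the recent preprint [B, Theorem 9], which treats all functions with convex second derivative.

Theorem 1 is proved by a different method, in Section 4. We combine a trace formula in the style of Zakharov–Faddeev [ZF] with a sharp lower bound on the perturbation determinant along the continuous spectrum.

## 2. A matrix inequality

**Proposition 5.** *Let $A=\sum_a aP_a$ and $B=\sum_b bQ_b$ be the spectral decompositions of two positive definite matrices. Then*

$$
\operatorname{Tr}F(A^{1/2}B^{-1}A^{1/2})\le\sum_{a,b}F(a/b)\operatorname{Tr}P_aQ_b,\tag{6}
$$

$$
\operatorname{Tr}(A-B)_+^3\le\sum_{a,b}(a-b)_+^3\operatorname{Tr}P_aQ_b.\tag{7}
$$

*Proof.* The function $F$ is $C^2$ on $(0,\infty)$, and $F'(t)=(1-1/t)_+^2\ge0$. Put $g(t)=tF'(t)$. Then

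$$
g(t)\le t+t^{-1}-2\quad\text{for all }t>0,\qquad\text{with equality for }t\ge1 .
$$

We truncate both matrices at the same level $c>0$:

$$
A_c=\min(A,c),\qquad B_c=\min(B,c),\qquad Z=A_c^{1/2}B_c^{-1/2},\qquad K=ZZ^*.
$$

The function $\Phi(c)=\operatorname{Tr}F(K)$ is continuous and piecewise $C^1$. For small $c$ we have $K=1$ and $\Phi=0$. For large $c$, $\Phi$ is the left side of (6).

Let $c$ lie outside both spectra, and put $P=\mathbf 1(A>c)$ and $Q=\mathbf 1(B>c)$. Then $c\,\partial_cZ=\frac12(PZ-ZQ)$, so

$$
c\,\partial_cK=\tfrac12(PK+KP)-ZQZ^*.
$$

Since $F'(K)\ge0$ and $ZQZ^*\ge0$,

$$
c\,\Phi'(c)=\operatorname{Tr}Pg(K)-\operatorname{Tr}F'(K)ZQZ^*\le\operatorname{Tr}P(K+K^{-1}-2).
$$

On the range of $P$ the matrix $A_c$ equals $c$. Therefore $PKP=P\,cB_c^{-1}P$ and $PK^{-1}P=P\,c^{-1}B_cP$. Since $cB_c^{-1}=\max(cB^{-1},1)$, we have $cB_c^{-1}+c^{-1}B_c-2=g(cB^{-1})$. Thus

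$$
c\,\Phi'(c)\le\operatorname{Tr}Pg(cB^{-1})=\sum_{a>c}\sum_b g(c/b)\operatorname{Tr}P_aQ_b .
$$

Integrating against $dc/c$ and using $\int_0^ag(c/b)\,dc/c=F(a/b)$ gives (6).

For (7), apply (6) to $1+\varepsilon A$ and $1+\varepsilon B$. The matrix on the left is $1+\varepsilon(A-B)+O(\varepsilon^2)$, and $F(1+t)=t_+^3/3+O(t^4)$. Divide by $\varepsilon^3$ and let $\varepsilon\downarrow0$. ∎

## 3. Proofs of Theorem 2, Corollary 3 and Theorem 4(a)

Let $A,B\ge0$ be self-adjoint operators with quadratic forms $\mathfrak a,\mathfrak b$. Let $\mathcal D$ be the intersection of their form domains. Define

$$
E_j=\sup_S\min_{0\ne u\in S}\frac{\mathfrak a[u]-\mathfrak b[u]}{\|u\|^2},\qquad
\lambda_j=\sup_S\min_{0\ne u\in S}\frac{\mathfrak a[u]}{\mathfrak b[u]},\tag{8}
$$

where $S$ runs over the $j$-dimensional subspaces of $\mathcal D$. Whenever $\lambda_j$ appears we assume $\ker B=0$.

In the setting of (1), the positive $E_j$ are the moduli of the negative eigenvalues of $B-A$. When the Birman–Schwinger operator $A^{1/2}B^{-1}A^{1/2}$ is compact, the positive $\lambda_j$ are its nonzero eigenvalues. In general, the left sides of (3) and (5) mean $\sum F(\lambda_j)$ and $\sum(E_j)_+^\gamma$. We write $\|\cdot\|_2$ for the Hilbert–Schmidt norm.

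**Proposition 6.** *Let $\mu$ be a Borel measure on $[0,\infty)^2$ such that*
$$\|\mathbf 1_I(A)\mathbf 1_J(B)\|_2^2\le\mu(I\times J)$$
*for all intervals $I\subset(0,\infty)$ and $J\subset[0,\infty)$. Then*

$$
\sum_jF(\lambda_j)\le\int_{a>b} F(a/b)\,d\mu(a,b),\qquad\sum_j(E_j)_+^3\le\int_{a>b}(a-b)^3\,d\mu(a,b).
$$

*Proof.* Finitely many almost optimal subspaces in (8) span a finite-dimensional space. So it suffices to prove the bounds with $\mathcal D$ replaced by an arbitrary finite-dimensional subspace $\mathcal S\subset\mathcal D$. The values (8) then depend continuously on the restrictions of $\mathfrak a$ and $\mathfrak b$ to $\mathcal S$.

Let $M\ge2$ be an integer and $\delta=1/M$. For $t\ge0$, define $\alpha(t)$ by rounding $t$ down to a multiple of $\delta$ and then taking the nearest point of $[\delta,M]$. Define $\beta(t)$ in the same way, but rounding up. Then

$$
\alpha(a)>\beta(b)\quad\Longrightarrow\quad b\le\beta(b)<\alpha(a)\le a.\tag{9}
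$$

As $M\to\infty$, the forms of $\alpha(A)$ and $\beta(B)$ converge on $\mathcal S$ to $\mathfrak a$ and $\mathfrak b$, by dominated convergence. It therefore suffices to bound the max–min values of these forms on $\mathcal S$.

Write $\alpha(A)=\sum_s sP_s$ and $\beta(B)=\sum_t tQ_t$; both sums are finite. Let $P_s'\le P_s$ and $Q_t'\le Q_t$ be the orthogonal projections onto $P_s\mathcal S$ and $Q_t\mathcal S$. Their ranges span a finite-dimensional space $\mathcal K\supset\mathcal S$. On $\mathcal K$ consider the positive definite matrices

$$
A'=\delta+\sum_s(s-\delta)P_s',\qquad B'=M-\sum_t(M-t)Q_t'.
$$

For $u\in\mathcal S$ we have $P'_su=P_su$ and $Q'_tu=Q_tu$. Hence $A'$ and $B'$ have the same forms on $\mathcal S$ as $\alpha(A)$ and $\beta(B)$. For $s>\delta$ and $t<M$, their spectral projections are $P_s'$ and $Q_t'$.

Let $\phi(a,b)$ be $F(a/b)$ or $(a-b)^3$, as appropriate. By the max–min principle and Proposition 5, the sum to be estimated is at most

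$$
\sum_{s>t}\phi(s,t)\|P_s'Q_t'\|_2^2\le\sum_{s>t}\phi(s,t)\,\mu\big(\alpha^{-1}(s)\times\beta^{-1}(t)\big)\le\int_{a>b}\phi\,d\mu .
$$

The last step uses (9). ∎

**Proof of Theorem 4(a) and Theorem 2.** Take $A=V$ and $B=T(-\mathrm i\nabla)$. By Plancherel's theorem,

$$
\|\mathbf 1_I(A)\mathbf 1_J(B)\|_2^2=(2\pi)^{-d}\,|\{V\in I\}|\;|\{T\in J\}|.
$$

So we may take for $\mu$ the image of $(2\pi)^{-d}dx\,d\xi$ under $(x,\xi)\mapsto(V(x),T(\xi))$. This gives (3), and (5) for $\gamma=3$. For $\gamma>3$, apply the latter to $T+\tau$ and integrate using (2).

Now let $T=|\xi|^{2l}$ with $\kappa>1$. By the layer cake formula, the right side of (3) equals

$$
\Big(\int_1^\infty F'(t)\,t^{-\kappa}dt\Big)L^{\rm cl}_{l,0,d}\int V^\kappa=\frac{2}{\kappa(\kappa^2-1)}\,L^{\rm cl}_{l,0,d}\int V^\kappa .\tag{10}
$$

The left side equals $\int_1^\infty F'(t)\,N(T-V/t)\,dt$. Take $V\in C_c^\infty$, replace it by $sV$, and let $s\to\infty$. Weyl's law and Fatou's lemma show that the ratio of the two sides tends to $1$. ∎

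**Proof of Corollary 3.** If $j\le N(T-V)$, then $\lambda_j>1$. Apply (3) to $\theta V$ with $\theta>1$. The left side is at least $F(\theta)N(T-V)$, so (10) gives (4).

The choices $\theta=10.5,\ 5,\ 3.5$ give
$$R(3/2)<6.365,\qquad R(2)<5.271,\qquad R(5/2)<4.928.$$
Since $L^{\rm cl}_{1,0,3}=1/(6\pi^2)$, we obtain $L_{1,0,3}<0.1075$.

For larger $\kappa$ take $\theta=e^{3/\kappa}$ and use $F(e^s)=2(\sinh s-s)$. With $c_m=3^{2m+3}/(2m+3)!$ this gives

$$
R(\kappa)\le e^3\Big(c_0-\sum_{m\ge1}(c_{m-1}-c_m)\kappa^{-2m}\Big)^{-1}.
$$

The $c_m$ decrease, so the right side decreases in $\kappa$. It is below $4.777$ at $\kappa=3$ and tends to $2e^3/9<4.464$. ∎

**Remarks.**

1. Lieb's path integral argument proves (3) for the Laplacian with $F$ replaced by $F_a(\lambda)=\int_0^\infty(\lambda t-a)_+e^{-t}\,dt/t$, where $a>0$. Two integrations by parts give $F_a(\lambda)=\frac a2\int_0^\infty F(\lambda t/a)\,te^{-t}\,dt$. So Lieb's inequality is an average of (3) over coupling constants, and it needs no positivity of the heat kernel. Our gain comes from removing this average.

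2. Inequalities (3), (4) and (5) also hold when the values $V(x)$ are nonnegative compact operators on an auxiliary Hilbert space, with a trace over that space on the right. One replaces $|\{V\in I\}|$ by $\int\operatorname{tr}\mathbf 1_I(V(x))\,dx$ in the proof.

## 4. Proof of Theorem 1

By (2) it suffices to treat $\gamma=3/2$. We may assume $0\le V\in C_c^\infty(\mathbb R)$. Indeed, convergence of potentials in $L^{3/2+\kappa}$ gives pointwise convergence of the forms on $H^l(\mathbb R)$, and the values $E_j$ in (8) are lower semicontinuous under such convergence.

Put $n=2l\ge4$, so that $\kappa=1/n$. Let $H_0=(-1)^l\partial^n$, and define

$$
\omega_j=-\mathrm i\,e^{\mathrm i\pi j/l}\quad(0\le j<n),\qquad\sigma=\sum_{j=1}^{l-1}\omega_j=\cot(\pi\kappa)>0 .
$$

For $z\notin[0,\infty)$, the operator $K(z)=V^{1/2}(H_0-z)^{-1}V^{1/2}$ is trace class. The determinant $D(z)=\det(1-K(z))$ is analytic. Its zeros, counted with multiplicity, are the negative eigenvalues $-E_j$ of $H_0-V$. We use standard properties of determinants from [Si].

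The main step is the following estimate.

**Proposition 7.** *For every $\lambda>0$,*

$$
\log|D(\lambda+\mathrm i0)|\ge\sigma\int_{\mathbb R}\big((\lambda+V)^\kappa-\lambda^\kappa\big)\,dx .\tag{11}
$$

We prove it in §§4.1–4.3 and deduce the theorem in §4.4.

### 4.1 The determinant as a minor

Formulas of this kind are known; see [ÖY]. We derive the one we need.

Write $z=k^n$ with $0<\arg k<\pi/l$. The roots of $(-1)^l\zeta^n=z$ are $\zeta_j=k\omega_j$. They have positive real part for $j<l$ and negative real part for $j\ge l$. With $c_j=\zeta_j/(nz)$, the function

$$G_0(x)=\mathbf 1_{x>0}\sum_{j=0}^{n-1}c_je^{\zeta_jx}$$

solves $(H_0-z)G_0=\delta$. The resolvent is convolution with

$$
G(x)=G_0(x)-\sum_{j<l}c_je^{\zeta_jx}.
$$

In particular,

$$
|G(x)|\le\tfrac12|k|^{1-n},\qquad\operatorname{Tr}K(z)=G(0)\int V=-\kappa\,(\sigma-\mathrm i)\,k^{1-n}\int V.\tag{12}
$$

Let $y_j$ be the solution of

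$$
(-1)^ly^{(n)}=Uy,\qquad U=k^n+V,\tag{13}
$$

that equals $e^{\zeta_jx}$ to the left of $\operatorname{supp}V$. It is entire in $k$ and satisfies $y_j=e^{\zeta_jx}+G_0*(Vy_j)$. To the right of $\operatorname{supp}V$ we therefore have

$$
y_j=\sum_{m=0}^{n-1}M_{mj}e^{\zeta_mx},\qquad M_{mj}=\delta_{mj}+c_m\int e^{-\zeta_mx}Vy_j\,dx .
$$

Let $K_0$ be the Volterra operator with kernel $V^{1/2}(x)G_0(x-x')V^{1/2}(x')$. Then $K_0-K$ has the finite rank kernel
$$\sum_{m<l}c_m\,V^{1/2}(x)e^{\zeta_mx}\,e^{-\zeta_mx'}V^{1/2}(x').$$
So $K_0$ is trace class and quasinilpotent, and $\det(1-K_0)=1$. Also $(1-K_0)^{-1}V^{1/2}e^{\zeta_jx}=V^{1/2}y_j$. Factoring out $1-K_0$ gives

$$
D(k^n)=\det(M_{mj})_{0\le m,j\le l-1}.\tag{14}
$$

The right side is meromorphic in $k\in\mathbb C$, with no pole except possibly at $0$. For $k>0$ it equals $D(k^n+\mathrm i0)$.

In §§4.2–4.3 we fix $k>0$ and put $r=l-1$. The modes $j=1,\dots,r$ grow exponentially, the modes $j=0$ and $j=l$ oscillate, and the others decay. Set

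$$
D_+=\det(M_{mj})_{1\le m,j\le r}.
$$

### 4.2 The growing modes

**Lemma 8.** *We have $D_+>0$ and $\log D_+\ge\sigma\int(U^{1/n}-k)\,dx$.*

The positivity of the system (15) below is familiar from the theory of cyclic feedback systems; compare [MS]. Here it yields the exact semiclassical growth rate as a lower bound.

*Proof.* For a subset $I=\{a_1<\dots<a_r\}$ of $\mathbb Z_n=\{0,\dots,n-1\}$, define

$$
w_I(x)=(2\mathrm i)^{-r(r-1)/2}\det\big(y_j^{(a_p)}(x)\big)_{p,j=1}^r,\qquad v_I=\prod_{p<q}\sin\frac{\pi(a_q-a_p)}{n}>0 .
$$

The number $v_I$ is the product of half the distances between the points $e^{2\pi\mathrm ia/n}$, $a\in I$. So it is invariant under the rotation $a\mapsto a+1$ and the reflection $a\mapsto-a$ of $\mathbb Z_n$.

*Step 1: a system with positive coefficients.* Draw an arrow $I\to J$ with label $a$ if $a\in I$, $a+1\notin I$ and $J=(I\setminus\{a\})\cup\{a+1\}$, with addition modulo $n$. Differentiating the determinant row by row gives

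$$
w_I'=\sum_{J:\,I\to J}u_{IJ}\,w_J,\qquad u_{IJ}=\begin{cases}U(x)&\text{if the label is }n-1,\\ 1&\text{otherwise.}\end{cases}\tag{15}
$$

Indeed, if $a+1\in I$, differentiating row $a$ produces two proportional rows. For the label $n-1$, equation (13) contributes the factor $(-1)^lU$. Moving the last row to the top contributes $(-1)^{r-1}=(-1)^l$, so the two signs cancel.

*Step 2: behaviour at $\pm\infty$.* Since $\omega_j=e^{\mathrm i\pi(j-l/2)/l}$, Vandermonde's formula gives
$$\det(\omega_j^{a_p})_{p,j=1}^r=(2\mathrm i)^{r(r-1)/2}v_I.$$
With $s(I)=\sum_pa_p$, it follows that

$$
w_I(x)=k^{s(I)}v_I\,e^{k\sigma x}\quad\text{to the left of }\operatorname{supp}V.\tag{16}
$$

These values are positive, and so are the coefficients $u_{IJ}$. Hence $w_I>0$ on all of $\mathbb R$.

To the right of $\operatorname{supp}V$, expand $w_I$ by the Cauchy–Binet formula. The number $\operatorname{Re}\omega_m=\sin(\pi m/l)$ is positive exactly for $m=1,\dots,r$. So this set of modes strictly dominates every other set of $r$ modes, and

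$$
e^{-k\sigma x}w_I(x)\to D_+\,k^{s(I)}v_I\qquad(x\to+\infty).\tag{17}
$$

In particular $D_+\ge0$.

*Step 3: a probability measure on the arrows.* Inserting (16) into (15) in the case $V=0$, $k=1$ gives $\sum_{J:I\to J}v_J=\sigma v_I$. Reflection reverses all arrows, so also $\sum_{I:I\to J}v_I=\sigma v_J$. Put

$$
\rho_I=\frac{v_I^2}{\sum_{I'} v_{I'}^2},\qquad q_{IJ}=\frac{v_Iv_J}{\sigma\sum_{I'} v_{I'}^2}\quad(I\to J).
$$

Then $q$ is a probability measure on the arrows, and both of its marginals equal $\rho$. By rotation invariance, the arrows with any given label have total mass $1/n$.

*Step 4: the arithmetic–geometric mean inequality.* Let $\varphi_I=w_I/v_I$ and $\Psi=\sum_I\rho_I\log\varphi_I$. By (15),

$$
\Psi'=\sigma\sum_{I\to J}q_{IJ}\,u_{IJ}\frac{\varphi_J}{\varphi_I}\ \ge\ \sigma\prod_{I\to J}\Big(u_{IJ}\frac{\varphi_J}{\varphi_I}\Big)^{q_{IJ}}=\sigma\,U^{1/n}.
$$

The factors $\varphi$ cancel because the two marginals agree. Thus $(\Psi-k\sigma x)'\ge\sigma(U^{1/n}-k)$. By (16) and (17), the total increment of $\Psi-k\sigma x$ over $\mathbb R$ is $\log D_+$. This excludes $D_+=0$ and proves the lemma. ∎

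### 4.3 The oscillating modes

**Lemma 9.** $|D(k^n+\mathrm i0)|\ge D_+$.

*Proof.* Since $D_+\ne0$, there is a solution $y=y_0+\sum_{j=1}^r t_jy_j$ that contains none of the modes $1,\dots,r$ to the right of $\operatorname{supp}V$. Up to terms that decay exponentially together with their derivatives,

$$
y=e^{-\mathrm ikx}\quad(x\to-\infty),\qquad y=\alpha e^{-\mathrm ikx}+\beta e^{\mathrm ikx}\quad(x\to+\infty).
$$

By (14) and the Schur complement formula, $\alpha=D(k^n+\mathrm i0)/D_+$.

Consider the current

$$
\mathcal J=\operatorname{Im}\sum_{p=0}^{l-1}(-1)^p\,\overline{y^{(p)}}\,y^{(n-1-p)}.
$$

Since $U$ is real, $\mathcal J'=\operatorname{Im}\big(\bar y\,y^{(n)}+(-1)^{l-1}|y^{(l)}|^2\big)=0$. For the free solution $\alpha e^{-\mathrm ikx}+\beta e^{\mathrm ikx}$ the current is also constant. It therefore equals its mean value, which is $(-1)^l\,l\,k^{n-1}(|\alpha|^2-|\beta|^2)$.

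Comparing the limits at $\pm\infty$ gives $|\alpha|^2-|\beta|^2=1$. Hence $|\alpha|\ge1$. ∎

Lemmas 8 and 9 prove Proposition 7.

### 4.4 The trace formula

By (14), $D$ is meromorphic in $k$, so there are only finitely many eigenvalues $-E_j\in[-\max V,0)$. By (11) and $D(\bar z)=\overline{D(z)}$, the boundary values of $D$ on $(0,\infty)$ do not vanish.

Let $D_2=De^{\operatorname{Tr}K}$ be the regularized determinant. When $\|K\|_2\le1/2$, the series $\log D_2=-\sum_{m\ge2}\operatorname{Tr}K^m/m$ gives

$$
|\log D_2(z)|\le\|K(z)\|_2^2=\iint V(x)\,|G(x-x')|^2\,V(x')\,dx\,dx'.
$$

By (12) and $n\ge4$, we have $|z|^{3/2}|G(x)|^2\le1/4$ for $|z|\ge1$. For $x\neq0$ this quantity tends to $0$ as $z\to\infty$ along any ray with $0<\arg z<2\pi$. Consequently $w^3\log D_2(w^2)$ is bounded for large $|w|$ in the upper half-plane, and it tends to $0$ along each ray in the open half-plane.

For $\operatorname{Im}w>0$ define the analytic function

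$$
h(w)=\log\Big(D_2(w^2)\prod_j\frac{w+\mathrm i\sqrt{E_j}}{w-\mathrm i\sqrt{E_j}}\Big),\qquad h(\infty)=0 .
$$

It extends continuously to $\mathbb R\setminus\{0\}$. By (12) and (14), $h(w)=O(|w|^{-2+2/n})$ near $0$. So $w^2h(w)$ is continuous on the closed upper half-plane. For large $w$,

$$
\log\frac{w+\mathrm i\sqrt E}{w-\mathrm i\sqrt E}=\frac{2\mathrm iE^{1/2}}{w}-\frac{2\mathrm iE^{3/2}}{3w^3}+O(|w|^{-5}).
$$

Integrate $w^2h(w)$ over the upper semicircle from $\Lambda$ to $-\Lambda$. The terms with $E_j^{1/2}$ contribute zero. The contribution of $\log D_2$ tends to zero as $\Lambda\to\infty$, by dominated convergence. So the integral tends to $\frac{2\pi}3\sum_jE_j^{3/2}$.

Apply Cauchy's theorem, take real parts and substitute $\lambda=w^2$. This gives

$$
\sum_jE_j^{3/2}=-\frac3{2\pi}\lim_{\Lambda\to\infty}\int_0^{\Lambda^2}\lambda^{1/2}\log|D_2(\lambda+\mathrm i0)|\,d\lambda.\tag{18}
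$$

By (11) and (12),

$$
-\log|D_2(\lambda+\mathrm i0)|\le\sigma\int_{\mathbb R}\big[\lambda^\kappa+\kappa\lambda^{\kappa-1}V-(\lambda+V)^\kappa\big]dx .
$$

The bracket equals $\kappa(1-\kappa)\int_0^V(V-t)(\lambda+t)^{\kappa-2}dt$, which is nonnegative. Since $\kappa<1/2$, Euler's beta integral gives

$$
\int_0^\infty\lambda^{1/2}\big[\lambda^\kappa+\kappa\lambda^{\kappa-1}V-(\lambda+V)^\kappa\big]d\lambda
=\frac{\kappa\,\Gamma(\frac32)\Gamma(\frac12-\kappa)\Gamma(\frac12+\kappa)}{\Gamma(1-\kappa)\Gamma(\kappa+\frac52)}\,V^{\kappa+3/2}.
$$

By the reflection formula,
$$\sigma=\cot\pi\kappa=\frac{\Gamma(\kappa)\Gamma(1-\kappa)}{\Gamma(\frac12+\kappa)\Gamma(\frac12-\kappa)}.$$
Inserting these into (18) yields

$$
\sum_jE_j^{3/2}\le\frac{\Gamma(\frac52)\Gamma(\kappa+1)}{\pi\,\Gamma(\kappa+\frac52)}\int V^{\kappa+3/2}\,dx=L^{\rm cl}_{l,3/2,1}\int V^{\kappa+3/2}\,dx .
$$

This proves Theorem 1. ∎

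## 5. Proof of Theorem 4(b)

Let $d=1$ and $l<1/4$. Suppose that $L_{l,\gamma,1}=L^{\rm cl}_{l,\gamma,1}$ for some $\gamma<3$. By (2) we may assume $2+4l<\gamma<3$. Put $f(s)=s_+^\gamma$, which is convex and $C^2$, and put $t(p)=1-|p|^{2l}$.

Fix $0<k<1/2$, $0<\varepsilon<1/2$ and an integer $M\ge2/k$. For $N\in\mathbb N$ let $X=2\pi N/k$, and define

$$
V=(1+2\varepsilon\cos kx)\mathbf 1_{[0,X]},\qquad e_p=X^{-1/2}e^{\mathrm ipx}\mathbf 1_{[0,X]}\quad\big(p\in\tfrac kN\mathbb Z\big).
$$

The $e_p$ are orthonormal. We have $\big||\xi|^{2l}-|p|^{2l}\big|\le|\xi-p|^{2l}$, and $\mathbf 1_{[0,1]}\in H^{2l}$ because $2l<1/2$. By scaling, $\|((-\Delta)^l-|p|^{2l})e_p\|\le CX^{-2l}$. Hence

$$
\langle e_q,(V-(-\Delta)^l)e_p\rangle=t(p)\,\delta_{pq}+\varepsilon\,\mathbf 1_{|p-q|=k}+O(X^{-2l}).
$$

Let $h_\varepsilon(\xi)$ be the tridiagonal matrix with diagonal entries $t(\xi+mk)$, $|m|\le M$, and off-diagonal entries $\varepsilon$. For each $\xi=jk/N$ with $0\le j<N$, regard its eigenvectors as combinations of the functions $e_{\xi+mk}$. Together they form an orthonormal family $(u_i)$. By Jensen's inequality,

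$$
\sum_if\big(\langle u_i,(V-(-\Delta)^l)u_i\rangle\big)\le\operatorname{Tr}((-\Delta)^l-V)_-^\gamma.
$$

Apply the assumed semiclassical bound to the right side, divide by $X$, and let $N\to\infty$. We obtain

$$
\int_0^k\operatorname{Tr}f(h_\varepsilon(\xi))\,d\xi\le\int_0^{2\pi}\!\!\int_{\mathbb R}f\big(t(p)+2\varepsilon\cos\vartheta\big)\,dp\,\frac{d\vartheta}{2\pi}.
$$

The two sides agree to first order in $\varepsilon$. The second derivative of a trace function is given by the divided differences of $f'$. Comparing the coefficients of $\varepsilon^2$ therefore gives $\int_{\mathbb R}\eta(p)\,dp\le0$, where

$$
\eta(p)=\int_0^1f''\big((1-s)t(p)+s\,t(p+k)\big)\,ds-\frac{f''(t(p))+f''(t(p+k))}2 .
$$

We estimate $\eta$ with positive constants independent of $k$.

- On $[-1,1-k]$, both $t(p)$ and $t(p+k)$ lie in $[0,1]$. There $f''(s)=\gamma(\gamma-1)s^{\gamma-2}$ is uniformly concave, so $\eta(p)\ge c\,(t(p)-t(p+k))^2\ge0$. On $[0,k]$ this is at least $c'k^{4l}$.
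- On $(-1-k,-1)\cup(1-k,1)$, both values are $O(k)$, so $|\eta|\le Ck^{\gamma-2}$.
- Elsewhere $\eta=0$.

Thus $\int\eta\ge c'k^{1+4l}-2Ck^{\gamma-1}$. Since $\gamma>2+4l$, this is positive for small $k$, a contradiction. ∎

## 6. What remains open

We do not claim that the exponent $3/2$ in Theorem 1 is optimal for $l\ge2$. We do not know whether the theorem extends to non-integer $l>1$, or to $d\ge2$, in the range $3/2\le\gamma<3$. Lemma 8 uses that the potential is scalar, so the lifting argument of [LW] does not apply. The sharp CLR constant is not determined here.

## References

[AL] M. Aizenman, E. H. Lieb, On semi-classical bounds for eigenvalues of Schrödinger operators, *Phys. Lett. A* 66 (1978), 427–429.

[B] *A non-commutative binomial theorem, extensions, and applications*, preprint, arXiv:2611.33774 (2026).

[CR] T. Carvalho Corso, T. Ried, On a variational problem related to the Cwikel–Lieb–Rozenblum and Lieb–Thirring inequalities, *Comm. Math. Phys.* 406 (2025).

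[FÖ] C. Förster, J. Östensson, Lieb–Thirring inequalities for higher order differential operators, arXiv:math-ph/0412054 (2004).

[FHN] R. L. Frank, B. Helffer, F. Nicoleau, Optimal Riesz mean inequalities for the Coulomb Hamiltonian, arXiv:2610.34181 (2026).

[FHJN] R. L. Frank, D. Hundertmark, M. Jex, P. T. Nam, The Lieb–Thirring inequality revisited, *J. Eur. Math. Soc.* 23 (2021), 2583–2600.

[HKRV] D. Hundertmark, P. Kunstmann, T. Ried, S. Vugalter, Cwikel's bound reloaded, *Invent. Math.* 231 (2023), 111–167.

[HLT] D. Hundertmark, E. H. Lieb, L. E. Thomas, A sharp bound for an eigenvalue moment of the one-dimensional Schrödinger operator, *Adv. Theor. Math. Phys.* 2 (1998), 719–731.

[LW] A. Laptev, T. Weidl, Sharp Lieb–Thirring inequalities in high dimensions, *Acta Math.* 184 (2000), 87–111.

[Li] E. H. Lieb, Bounds on the eigenvalues of the Laplace and Schroedinger operators, *Bull. Amer. Math. Soc.* 82 (1976), 751–753.

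[LT] E. H. Lieb, W. Thirring, Inequalities for the moments of the eigenvalues of the Schrödinger Hamiltonian and their relation to Sobolev inequalities, in *Studies in Mathematical Physics*, Princeton Univ. Press, 1976, 269–303.

[MS] J. Mallet-Paret, H. L. Smith, The Poincaré–Bendixson theorem for monotone cyclic feedback systems, *J. Dynam. Differential Equations* 2 (1990), 367–421.

[ÖY] J. Östensson, D. R. Yafaev, A trace formula for differential operators of arbitrary order, *Oper. Theory Adv. Appl.* 218 (2012), 541–570.

[RS] L. Read, M. R. Schulz, The sharp one-dimensional Lieb–Thirring inequality for the sum of eigenvalues, arXiv:2609.10478 (2026).

[Si] B. Simon, *Trace Ideals and Their Applications*, 2nd ed., Amer. Math. Soc., 2005.

[ZF] V. E. Zakharov, L. D. Faddeev, Korteweg–de Vries equation: a completely integrable Hamiltonian system, *Funct. Anal. Appl.* 5 (1971), 280–287.
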